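\documentclass[aps,prd,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\bk}{{\bf k}}
\newcommand{\bl}{{\bf l}}
\newcommand{\bx}{{\bf x}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cH}{{\cal H}}

\begin{document}

\title{On Massive Radiation from Thin Abelian-Higgs Strings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study critically coupled Abelian-Higgs strings in the limit in which their width $\delta$ is small compared with the other lengths in the problem. The sum of the stress tensor and the topological string current is positive on every pair of future-directed light rays, and we use this to control the full nonlinear field equations. In flat space we prove that polygonal strings follow the Nambu motion through any number of kink collisions, radiating a vanishing fraction of their energy, everywhere outside the causal future of their intersections. We deduce that every non-degenerate, non-self-intersecting Nambu loop, including those with cusps, is a limit of field theory solutions for all time. For smooth strings in an expanding universe we bound the radiated energy by $O(\delta^2)$, both for the physical equations and for the `fat string' algorithm. The earlier theorem for Nambu motion applies only in flat space and stops at the first singularity. Our results rule out a width-independent radiative loss for these motions. They do not treat reconnection.
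\end{abstract}

\maketitle

\section{Introduction}

Networks of vortex-strings can be described either by a field theory or by the Nambu action for their cores (for a review see \cite{VS}). Cosmological predictions depend on how well the two descriptions agree. A Nambu network loses energy into long-lived loops, which decay gravitationally, whereas the field theory can also emit massive radiation. Simulations of the latter reach only modest ratios of the correlation length $L$ to the string width $\delta$, so the issue is whether this radiation survives as $\delta/L\to0$.

Vincent, Antunes and Hindmarsh argued that it does \cite{VAH}. Moore, Shellard and Martins \cite{MSM} fitted their simulations with a velocity-dependent one-scale (VOS) model, introduced a fat string algorithm for gauged strings, and concluded by extrapolation that it does not. Larger simulations have left the matter open. Networks continue to scale without producing stable loops \cite{H17}, and network loops decay in a time proportional to their length \cite{H21}, although they follow Nambu trajectories away from regions of high curvature \cite{BP23}. Loops built from straight segments radiate mainly at kink collisions, and their lifetime grows as the square of their length \cite{Mat}. Recent analytic treatments use an effective worldsheet action \cite{Aur} or perturbative emission from kinks and cusps \cite{PR}.

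The closest rigorous result is that of Czubak and Jerrard \cite{CJ}, which builds on ref.~\cite{Jer}. Given a smooth embedded Nambu worldsheet in flat space, initially at rest, they construct field theory solutions with energy $O(\delta^2)$ outside a neighbourhood of it. Their theorem allows a range of couplings and also controls the vortex profile. However, it ends before the first singularity, so it does not reach the kinks and cusps at which the radiation is actually seen. Singular worldsheets have been studied as generalised minimal surfaces \cite{BNO}, and scalar walls have been treated in curved backgrounds \cite{GJ}, but we know of no corresponding derivation for gauged strings in either setting.

The purpose of this paper is to carry the thin-string limit through these singularities, and into an expanding universe, at the critical coupling used in most simulations. After deriving a covariant positivity property, we prove that Nambu motion persists through kink collisions (Theorem~1). We then bound the radiation from smooth physical and fat strings in an arbitrary spatially flat FRW background (Theorem~2), and construct solutions which pass through cusps (Theorem~3). The first two are stability statements, valid for all initial data approaching the string, while the third is an existence statement. We end with the consequences for the VOS model and with the loss mechanisms which remain uncontrolled.

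\section{Field theory and Nambu strings}

\subsection{Field equations}

With conformal time $t$, comoving coordinates $\bx$ and scale factor $a(t)$, we take the action $\int a^2{\cal L}\,d^4x$, where
\begin{equation}
{\cal L}=D_\mu\phi^*D^\mu\phi-\tfrac12\delta^2F_{\mu\nu}F^{\mu\nu}-W^2,
\qquad W=\frac{1-|\phi|^2}{2\delta}.
\end{equation}
Here $D_\mu=\partial_\mu-iA_\mu$, indices are moved with $\eta={\rm diag}(1,-1,-1,-1)$, and the string tension is $2\pi$. The comoving width is $\delta(t)=\delta_0f(t)$. The smooth positive functions $a$ and $f$ are held fixed as $\delta_0\to0$, and we write $\cH=\dot a/a$ and $g=\dot f/f$.

Flat space has $a=f=1$, physical strings have $f=1/a$, and fat strings \cite{PRS} have $f=1$. The last is the Lagrangian form of the algorithm given in ref.~\cite{Bevis}. In the notation of ref.~\cite{MSM} it has $r_\phi=r_A=2$; the choice $r_A=0$ made there is not covered. All solutions are taken to be smooth and of finite energy. In flat space such solutions exist for all time \cite{EM} (see also \cite{CJ}).

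The stress tensor and the topological current are
\begin{align}
T_{\mu\nu}&=2\,{\rm Re}(D_\mu\phi^*D_\nu\phi)-2\delta^2F_{\mu\lambda}F_\nu{}^\lambda-\eta_{\mu\nu}{\cal L},\\
J^{\mu\nu}&=\tfrac12\epsilon^{\mu\nu\alpha\beta}\omega_{\alpha\beta},\qquad
\omega_{\alpha\beta}=2\,{\rm Im}(D_\alpha\phi^*D_\beta\phi)+2\delta\,WF_{\alpha\beta},
\end{align}
with $\epsilon^{0123}=1$. The form $\omega$ is the exterior derivative of ${\rm Im}(\phi^*D\phi)+A$, so $J$ is conserved identically.

Let $n=(1,0,0,0)$, $\rho=T^{00}$ and $Q=W^2-\frac12\delta^2F_{\mu\nu}F^{\mu\nu}$. Then $\delta\,\partial{\cal L}/\partial\delta=2Q$ and $T^\lambda{}_\lambda=2Q-2{\cal L}$. The Noether identity $\partial_\nu(a^2T^{\mu\nu})=-a^2n^\mu(2\cH{\cal L}+2gQ)$ therefore gives
\begin{equation}
\partial_\nu J^{\mu\nu}=0,\qquad
\partial_\nu(a^2T^{\mu\nu})=a^2n^\mu\left[\cH\,T^\lambda{}_\lambda-2(\cH+g)Q\right].
\label{cons}
\end{equation}

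\subsection{A positive tensor}

We work throughout with
\begin{equation}
M^{\mu\nu}=T^{\mu\nu}+J^{\mu\nu},\qquad M(p,q)=p_\mu q_\nu M^{\mu\nu}.
\end{equation}
In flat space it is conserved in each of its indices. Any two non-parallel future null vectors can be brought, by a proper Lorentz transformation and positive rescalings, to $k=(1,0,0,-1)$ and $l=(1,0,0,1)$. In this frame $J^{03}=\omega_{12}$, and we put
\[
B=|D_1\phi+iD_2\phi|^2+(\delta F_{12}-W)^2.
\]
Bogomol'nyi's rearrangement \cite{Bog} reads $|D_1\phi|^2+|D_2\phi|^2+\delta^2F_{12}^2+W^2-\omega_{12}=B$. It yields
\begin{align}
M(k,l)&=T^{00}-T^{33}-2J^{03}=2\left[B+\delta^2F_{03}^2\right],\label{b1}\\
\hat\sigma&\equiv2T^{00}-2J^{03}
=2\left[B+|D_0\phi|^2+|D_3\phi|^2+\delta^2(F_{0i}F_{0i}+F_{13}^2+F_{23}^2)\right].\label{b2}
\end{align}
We shall also need
\begin{equation}
R\equiv2Q+T^{11}+T^{22}
=2\left[|D_0\phi|^2-|D_3\phi|^2+\delta^2(F_{0i}F_{0i}+F_{03}^2-F_{13}^2-F_{23}^2)\right],
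\label{b3}
\end{equation}
which satisfies $|R|\le2\hat\sigma$.

Every future causal vector is a sum of future null vectors. Hence (\ref{b1}) implies that, at every point and for any field configuration,
\begin{equation}
M(p,q)\ge0\quad\hbox{for all future causal }p,q.
\label{pos}
\end{equation}
This is a local version of the bound familiar from the string charge in the supersymmetry algebra \cite{GS}. It implies $|M^{\mu\nu}|\le\rho$, and also the following estimates. Here $|p|$ is the Euclidean norm and $C$ denotes a constant independent of $\delta_0$.

\medskip\noindent{\bf Lemma.} {\it Let $M$ satisfy (\ref{pos}), let $k$ be null with $k^0=1$, and let $y\cdot k=0$. For every vector $q$,
\begin{equation}
|M(k,q)|\le C|q|\,M(k,n),\qquad |M(y,q)|\le C|y||q|\sqrt{\rho\,M(k,n)}.
\label{cs}
\end{equation}
The same holds with the two arguments of $M$ exchanged.}

\medskip\noindent{\it Proof.} By linearity we may take $q$ future causal with $q^0=1$. Then $2n-q$ is also future causal, so $0\le M(k,q)\le2M(k,n)$. For real $s$, the vector $k+sy+s^2|y|^2n$ has positive time component and square at least $s^2|y|^2(1-|s||y|)^2$. Thus
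\[
M(k,q)+sM(y,q)+s^2|y|^2M(n,q)\ge0
\]
for all $s$, and the discriminant gives the second estimate. $\square$

\medskip
For null vectors $k,l$ with $k^0=l^0=1$ we define the {\it excess}
\begin{equation}
\sigma=M(k,n)+M(n,l)\ge0.
\end{equation}
In the frame used above it equals $\hat\sigma$. In general, if $k\cdot l$ is bounded below, then $\sigma$ and the quantity $\hat\sigma$ computed in the rest frame of $k+l$ bound each other up to constants, by (\ref{pos}) and the Lemma.

\subsection{Nambu strings}

A Nambu string $\bx(t,s)$ in the gauge $\dot\bx\cdot\bx'=0$ obeys \cite{VS}
\begin{equation}
\ddot\bx+2\cH(1-\dot\bx^2)\dot\bx=\varepsilon^{-1}(\bx'/\varepsilon)',\qquad
\dot\varepsilon=-2\cH\varepsilon\dot\bx^2,
\end{equation}
where $\varepsilon=|\bx'|/\sqrt{1-\dot\bx^2}$. Its null tangents are $k=(1,\bk)$ and $l=(1,\bl)$, with $\bk=\dot\bx-\bx'/\varepsilon$ and $\bl=\dot\bx+\bx'/\varepsilon$. In terms of these the equation of motion is
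\begin{equation}
\partial_lk=\cH\left[(k\cdot l)\,n-l+(\bk\cdot\bl)\,k\right],
\label{ng}
\end{equation}
together with the same equation with $k\leftrightarrow l$. In flat space we set $\varepsilon=1$, so that $\bk=\bk(u)$ and $\bl=\bl(\bar u)$, with $u=t-s$ and $\bar u=t+s$.

For a worldsheet $\cS$, the stress tensor and topological current combine into the known product form \cite{SV}
\begin{equation}
M_\cS^{\mu\nu}=2\pi\int\varepsilon\,ds\;k^\mu l^\nu\,\delta^{(3)}(\bx-\bx(t,s)).
\label{MS}
\end{equation}
We call $M^{\mu0}$ and $M^{0\mu}$ the {\it densities}. They are equivalent to the energy density $\rho$, the momentum density $T^{0i}$ and the vorticity $J^{0i}$.

A sequence of solutions with $\delta_0\to0$ {\it tends to $\cS$ at time $t$} if its densities, integrated against any bounded continuous function, converge to those of (\ref{MS}). In that case the energy outside any fixed tube around the strings tends to zero, and the energy inside it tends to the Nambu value. No finite fraction of the energy has then been lost to radiation or stored in excitations of the core.

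\section{String evolution}

\subsection{Flat space strings with kinks}

We call a flat space loop {\it polygonal} if $\bk(u)$ and $\bl(\bar u)$ are piecewise constant and never take the same value. Its worldsheet is made of flat facets, whose edges are kinks and whose vertices are kink collisions. Such strings are the ones evolved in exact flat space Nambu codes.

\medskip\noindent{\bf Theorem 1.} {\it Let $\cS$ consist of finitely many polygonal loops in flat space. Let $\cal X$ be the closure of the set of events with $t\ge0$ at which two distinct points of the strings coincide. If a sequence of solutions tends to $\cS$ at $t=0$, then its densities converge to those of $\cS$ everywhere outside the causal future of $\cal X$. If $\cal X$ is empty, it tends to $\cS$ at every $t\ge0$.}

\medskip\noindent{\it Proof.} The energies are conserved and bounded. By (\ref{cons}) and $|M^{\mu\nu}|\le\rho$, the densities are uniformly Lipschitz in time when integrated against smooth compactly supported functions. Along a subsequence they therefore converge at every $t$, while the remaining components converge as measures on spacetime.

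The limit, again written $M$, satisfies (\ref{pos}), is conserved in both indices, and has densities which are weakly continuous in time. The Lemma applies to it on taking Radon--Nikodym derivatives with respect to $\rho$. The tensor $M_\cS$ has the same properties. We show that these properties alone force $M=M_\cS$.

{\it (i) Travelling waves.} Consider an open backward light cone on whose base the densities of $M$ and $M_\cS$ agree. Suppose that all strings crossing the base have the same $l$.

The current $M^{\mu\nu}l_\nu$ is conserved, and it is future causal by (\ref{pos}). Its charge in the shrinking sections of the cone cannot increase. The charge density $M(n,l)$ vanishes on the base, so it vanishes throughout the cone. The Lemma now gives $M^{\mu\nu}y_\nu=0$ for every $y$ orthogonal to $l$, that is,
\begin{equation}
M^{\mu\nu}=M^{\mu0}\,l^\nu.
\label{tw}
\end{equation}
Conservation in the second index becomes $\partial_lM^{\mu0}=0$. Every line parallel to $l$, followed backwards from inside the cone, reaches the base, so $M$ is determined by its densities there. The same applies to $M_\cS$, and hence $M=M_\cS$ in the cone. (This is the counterpart for $M$ of the exact travelling waves of ref.~\cite{VV}.) The argument also works if $k$ is the constant vector, or if no string crosses the base.

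{\it (ii) Cones without collisions.} Suppose the densities agree on the base of a backward cone whose closure contains no collision and no point of $\cal X$. Each point of the closure has a neighbourhood in which there is no string, or $k$ is constant, or $l$ is constant. By compactness there is a fixed height below which (i) applies to every smaller cone contained in this one. Advancing in time steps of half that height, we obtain $M=M_\cS$ in the whole cone.

{\it (iii) Collisions.} Let $\cal K$ be an open backward cone, based at $t=0$, whose closure misses $\cal X$. Let $t_*$ be the greatest time up to which $M=M_\cS$ in $\cal K$, and suppose it is below the apex. By continuity the densities agree at $t_*$.

Collisions are isolated, so we can choose $\tau>0$ such that none occurs for $t_*<t\le t_*+\tau$. We can also arrange that the closed future cones of the collisions in $\cal K$ at $t_*$, cut off at $t_*+\tau$, are disjoint and lie in $\cal K$. Step (ii) applies to every other point of $\cal K$ in this time interval. The difference $M'=M-M_\cS$ is thus supported in these future cones.

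Let $\cal C$ be one of them, with vertex $z$. Since $z\notin\cal X$, for small $\tau$ the worldsheet near $\cal C$ is
\[
z+\tfrac12(u\,k_\pm+\bar u\,l_\pm),
\]
where $u,\bar u$ are measured from the collision and the subscripts are their respective signs. The squared interval from $z$ is $\frac12u\bar u\,k_\pm\cdot l_\pm$, which is negative if $u\bar u<0$. So $\cal C$ meets only the facet $u,\bar u\ge0$, on which $M_\cS(n,l_+)=0$.

The total charge of the conserved current $M'^{\mu\nu}l_{+\nu}$ in $\cal C$ vanishes at $t_*$, and therefore at later times. It follows that the non-negative measure $M(n,l_+)$ has zero mass in $\cal C$. As before, both $M$ and $M_\cS$ satisfy (\ref{tw}) on $\cal C$, with $l=l_+$. Hence $M'$ satisfies (\ref{tw}) in a neighbourhood of $\cal C$. It is then transported along $l_+$ from zero data, and so vanishes. This contradicts the definition of $t_*$.

Every point outside the causal future of $\cal X$ lies in such a cone $\cal K$. The limit there does not depend on the subsequence, so the whole sequence converges. If $\cal X$ is empty, energy conservation shows that nothing escapes to infinity, which gives convergence against bounded functions. $\square$

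\medskip
The kinks may have any angle, and nothing has been assumed about the fields within a few widths of a collision. The reason is causal. The outgoing kinks travel on the light cone of the collision, leaving inside it a straight string with no excess energy to release.

\subsection{Strings in an expanding universe}

Now let $\cS$ consist of finitely many smooth closed Nambu strings which are embedded, disjoint and subluminal for $t_0\le t\le t_1$. We continue them slightly beyond this interval. Any point in a thin tube around $\cS$ is uniquely $X+y$, where $X\in\cS$ and $y$ is Minkowski-orthogonal to $\cS$ at $X$. We put $d^2=-y\cdot y$; at fixed time $d$ is comparable to the distance from the strings.

We extend the null tangents into a tube $d\le r_0$ by
\begin{equation}
\bk(X+y)=\frac{\bk(X)+g\,{\bf y}}{|\bk(X)+g\,{\bf y}|},\qquad
\bl(X+y)=\frac{\bl(X)+g\,{\bf y}}{|\bl(X)+g\,{\bf y}|},
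\label{ext}
\end{equation}
with $r_0$ small enough that $k\cdot l$ is bounded below. The terms in $g$ make the reference flow expand transversely at the same rate as the core.

Let $0\le\chi\le1$ be a smooth cut-off, equal to one for $d\le r_0/2$ and zero for $d\ge r_0$, and let $w=\chi d^2+1-\chi$. We measure the departure from Nambu motion by
\begin{equation}
\Delta(t)=a^2\int(\chi\sigma+w\rho)\,d^3x.
\end{equation}
This is a relative energy in the sense of Dafermos \cite{Daf}. The weight $d^2$ is taken from refs.~\cite{Jer,CJ}, and a related calibration is used for diffusive interfaces in ref.~\cite{FLS}.

\medskip\noindent{\bf Theorem 2.} {\it There is a constant $C$, depending only on $\cS$, $a$, $f$ and the choice of tube and cut-off, such that every solution on $[t_0,t_1]$ satisfies
\begin{equation}
\Delta(t)\le C\Delta(t_0).
\label{gron}
\end{equation}
A sequence which tends to $\cS$ at $t_0$ does so at every $t\in[t_0,t_1]$. There are initial data which tend to $\cS$ with $\Delta(t_0)\le C\delta_0^2$. For these, the energy farther than $r\le r_0$ from the strings is at most $C\delta_0^2/r^2$ throughout the interval.}

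\medskip\noindent{\it Proof.} The current $P^\nu=k_\mu M^{\mu\nu}+l_\mu M^{\nu\mu}$ is future causal and has $P^0=\sigma$. Let $e_1,e_2$ be an orthonormal basis of the plane orthogonal to $k$ and $l$, and let $\Pi=\sum_ie_i\otimes e_i$. We use (\ref{cons}), the identity $2J^{\mu0}=M^{\mu0}-M^{0\mu}$, and $2Q=R-M^{\mu\nu}\Pi_{\mu\nu}$, with $R$ evaluated in the rest frame of $k+l$. This gives
\begin{equation}
a^{-2}\partial_\nu(a^2P^\nu)=M^{\mu\nu}N_{\mu\nu}-2(\cH+g)R,
\label{div}
\end{equation}
where
\begin{align}
N(p,q)={}&p\cdot\partial_qk+q\cdot\partial_pl+2\cH\,p\cdot q+2(\cH+g)\Pi(p,q)\nonumber\\
&+\cH\left[q^0\,(k-l)\cdot p-p^0\,(k-l)\cdot q\right].
\end{align}
By (\ref{b3}), $|R|\le C\sigma$.

We expand $M^{\mu\nu}N_{\mu\nu}$ in the frame $(k,l,e_1,e_2)$, whose dual frame is proportional to $(l,k,e_1,e_2)$. The components $N(l,\cdot)$ and $N(\cdot,k)$ multiply $M(k,\cdot)$ and $M(\cdot,l)$, so by the Lemma they contribute $O(\sigma)$. Since $k$ and $l$ are null everywhere,
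\begin{equation}
N(k,l)=2\cH\,k\cdot l-2\cH\,k\cdot l=0
\end{equation}
identically. On $\cS$, the Nambu equations (\ref{ng}) give
\begin{equation}
N(e_i,l)=e_i\cdot\partial_lk-\cH e_i^0\,k\cdot l=0,\qquad
N(k,e_i)=e_i\cdot\partial_kl-\cH e_i^0\,k\cdot l=0.
\end{equation}
Also on $\cS$, the extension (\ref{ext}) has $\partial_yk=g(y-y^0k)$ for normal $y$, and similarly for $l$. Hence
\begin{equation}
N(e_i,e_j)=\left[-2g-2\cH+2(\cH+g)\right]\delta_{ij}=0.
\end{equation}
These last three sets of components are therefore $O(d)$ in the tube. Each multiplies a component of $M$ with a normal argument, which is $O(\sqrt{\sigma\rho})$ by the Lemma. Thus
\begin{equation}
|\partial_\nu(a^2P^\nu)|\le C(\sigma+d^2\rho).
\label{e1}
\end{equation}

Next, $\partial_\nu d^2=-2y_\nu$, and $y$ differs by $O(d^2)$ from a vector orthogonal to the extended $k$ and $l$. Since $2T^{0\nu}y_\nu=M(n,y)+M(y,n)$, the Lemma and (\ref{cons}) give
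\begin{equation}
|\partial_\nu(a^2d^2T^{0\nu})|\le C(\sigma+d^2\rho).
\label{e2}
\end{equation}
Consider the future causal current $K^\nu=a^2(\chi P^\nu+wT^{0\nu})$. For $d\le r_0/2$, its divergence is at most $CK^0$ by (\ref{e1}) and (\ref{e2}). Elsewhere the divergence is $O(\rho)$ and $w$ is bounded below, so the same bound holds. Integrating over backward cones which exhaust space and applying Gronwall's inequality, we obtain (\ref{gron}).

Suppose now that a sequence tends to $\cS$ at $t_0$. The quantity $\Delta$ is an integral of the densities against bounded continuous functions, and it vanishes for (\ref{MS}). So $\Delta(t_0)\to0$, and hence $\Delta(t)\to0$ uniformly. The total energy stays bounded by (\ref{cons}).

Any subsequential limit of $M$ at time $t$ is therefore supported on the strings and has $\sigma=0$. By the Lemma it has the form (\ref{MS}), with $2\pi\,ds$ replaced by some measure $\Phi(ds)$. Its vorticity is $\bx'\,\Phi(ds)$. This is divergence-free, so $\Phi(ds)=\Phi\,ds$ with $\Phi$ constant along each string.

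To find $\Phi$, extend $s$ into the tube around one string by $s(X+y)=s(X)$. Its gradient is single-valued, and
\[
\partial_\nu(\chi J^{\nu\mu}\partial_\mu s)=J^{\nu\mu}\partial_\nu\chi\,\partial_\mu s=O(w\rho).
\]
The corresponding charge tends to $\Phi\oint ds$, and its change in time tends to zero. Thus $\Phi=2\pi$, as it was initially.

The last assertion follows from (\ref{gron}), the form of $w$, and the initial data constructed next. $\square$

\medskip
The function $f$ enters the constant $C$ but not the limiting motion. Physical and fat strings thus converge to the same Nambu worldsheet, with the same order of bound on their radiation. This is the agreement which was found numerically in ref.~\cite{MSM}.

\subsection{Initial conditions}
\label{data}

The planar unit vortex satisfies $B=0$ and has flux $2\pi$. Its fields $|D\phi|$, $\delta|F|$, $\delta^2|\nabla F|$ and $W$ are bounded by $C\delta^{-1}e^{-c|y|/\delta}$ \cite{JT}.

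Let $y^1,y^2$ be the components of $y$ in a smooth orthonormal normal frame along $\cS$, oriented as in (\ref{b1}). We pull the vortex of width $\delta(t_0)$ back by the map $x\mapsto(y^1,y^2)$ and restrict $\phi$, $A_i$, $D_0\phi$ and $F_{0i}$ to $t=t_0$. For $r_0/2\le d\le r_0$ we interpolate to the vacuum in the unitary gauge, with exponentially small error. A global gauge exists because line bundles over $\mathbb R^3$ are trivial. These data have the profile of a boosted vortex at each point of the string, so they tend to $\cS$.

We have $dy^i(e_j)=\delta_{ij}+O(d)$, while $dy^i(k)$ and $dy^i(l)$ are $O(d)$. Each quantity which is squared in (\ref{b2}) is therefore $O(d\,\delta^{-1}e^{-cd/\delta})$. Integration gives $\Delta(t_0)=O(\delta^2)$.

It remains to impose Gauss's law. The residual is
\[
G=\delta^2\partial_iF_{0i}-{\rm Im}(\phi^*D_0\phi).
\]
Since $\partial y^i\cdot\partial y^j=-\delta_{ij}+O(d)$, its leading terms cancel by the planar field equation. What remains is $O(\delta^2d\,|\nabla F|+\delta^2|F|)$, so $\int G^2d^3x=O(\delta^2)$. We remove it by setting
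\begin{equation}
F_{0i}\to F_{0i}+\partial_i\psi,\qquad D_0\phi\to D_0\phi+i\psi\phi,\qquad
(-\delta^2\nabla^2+|\phi|^2)\psi=G.
\end{equation}
For a large fixed $K$, we have $|\phi|\ge\frac12$ on at least half of every ball of radius $K\delta$. The Poincar\'e inequality then bounds the operator below by a positive constant independent of $\delta$. So $\psi$ exists, is smooth and decaying, and
\[
\int(\delta^2|\nabla\psi|^2+|\phi|^2\psi^2)\,d^3x\le C\int G^2d^3x=O(\delta^2).
\]
The integrand of $\Delta$ is a non-negative quadratic form in $(D\phi,\delta F,W)$, bounded by $C\rho$. The corrected data therefore still have $\Delta(t_0)=O(\delta^2)$ and still tend to $\cS$.

For polygonal loops which are initially embedded and disjoint, we round each corner and switch off the velocity smoothly near it. As the rounded regions shrink, the densities converge to those of the polygons. Applying the construction above with $\delta\to0$ sufficiently fast gives data satisfying the hypothesis of Theorem~1.

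\subsection{Loops with cusps}

A flat space loop of invariant length $\Lambda$ is specified by two periodic curves $\bk(u)$ and $\bl(\bar u)$ on the unit sphere with equal integrals. It has a cusp where they meet \cite{KT}. We allow both curves to be piecewise $C^2$, with finitely many jumps.

Write $[\bk](u)$ for the straight segment joining $\bk(u^-)$ to $\bk(u^+)$, which is a single point except at a kink. We call the loop {\it non-degenerate} if $[\bk](u)$ and $[\bl](\bar u)$ are disjoint except at finitely many cusps. At each cusp we require that both curves be $C^2$, and that $\bk'$ and $\bl'$ be linearly independent and of unequal length. We also require the velocity ${\bf c}=\bk=\bl$ to differ from one cusp to another. These conditions say that the two curves are in general position.

\medskip\noindent{\bf Theorem 3.} {\it For every non-degenerate flat space loop which never intersects itself, there is a sequence of global solutions, with $\delta\to0$, which tends to the loop at every $t\ge0$.}

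\medskip\noindent{\it Proof.} We approximate $\bk$ and $\bl$ uniformly by the curves of non-self-intersecting polygonal loops. If the loop is already polygonal there is nothing to approximate, so we assume that one curve has a non-constant $C^2$ arc.

Let $\langle\cdot\rangle_I$ denote the mean over an interval. Integrating $\bx'=\frac12(\bl-\bk)$ shows that the loop intersects itself at some time if and only if
\begin{equation}
\langle\bk\rangle_I=\langle\bl\rangle_{\bar I}
\label{self}
\end{equation}
for some pair of intervals with a common length $0<\lambda\le\Lambda/2$.

Around each cusp take the square $|u|,|\bar u|<b$, measuring parameters from the cusp, and let $\cal U$ be the union of these squares. For small $b$, the parameter intervals belonging to different cusps are disjoint. There is a $\kappa>0$ such that
\begin{equation}
|\langle\bk\rangle_I-\langle\bl\rangle_{\bar I}|\ge\kappa
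\quad\hbox{unless }I\times\bar I\subset{\cal U}.
\label{gap}
\end{equation}
Otherwise, a sequence of counterexamples would have a subsequence converging either to a solution of (\ref{self}), or to a point where $[\bk]$ meets $[\bl]$. The first is excluded by hypothesis. The second is a cusp, and lies inside $\cal U$. Changes to the curves smaller than $\kappa/3$ can therefore create intersections only within $\cal U$.

We shall need to keep the loop closed as it is changed. On the non-constant arc, and outside the cusp intervals, fix two short intervals over which the curve has linearly independent integrals ${\bf m}_1,{\bf m}_2$. Infinitesimal rotations of these two vectors span $\mathbb R^3$. By the implicit function theorem, any small failure of closure can be repaired by comparably small rotations of the two pieces.

{\it (i) Removing the cusps.} At a given cusp put ${\bf p}=\bk'(0)$ and ${\bf q}=\bl'(0)$, and suppose $|{\bf p}|>|{\bf q}|$; otherwise exchange the two curves. For $|u|<b$, replace $\bk(u)$ by $\bk(\hat u)$, where $\hat u$ is $u$ rounded {\it away from zero} to a multiple of $h=b/N$. Do this at every cusp and restore closure. The total change is $O(h)$.

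Suppose that (\ref{self}) holds for the new curves with $I\times\bar I$ in the square, and call the common mean ${\bf m}$. Since all the vectors have unit length,
\[
\zeta\equiv2(1-{\bf m}\cdot{\bf c})
=\langle|\bk(\hat u)-{\bf c}|^2\rangle_I=\langle|\bl-{\bf c}|^2\rangle_{\bar I}.
\]
Taylor's theorem gives, with constants independent of $h$,
\begin{align}
\zeta&={\bf p}^2\langle\hat u^2\rangle\,[1+O(b)]={\bf q}^2\langle\bar u^2\rangle\,[1+O(b)],\label{t1}\\
{\bf m}-{\bf c}&={\bf p}\langle\hat u\rangle+O(\zeta)={\bf q}\langle\bar u\rangle+O(\zeta).
\end{align}
The vectors ${\bf p}$ and ${\bf q}$ are independent, so $\langle\bar u\rangle=O(\zeta)$. As $\zeta=O(b^2)$, we have $\langle\bar u^2\rangle=\lambda^2/12+O(b^2\zeta)$, and hence
\[
\zeta={\bf q}^2\lambda^2\,[1+O(b)]/12.
\]
On the other hand, $\langle\hat u^2\rangle\ge\langle u^2\rangle\ge\lambda^2/12$. Equation (\ref{t1}) then requires ${\bf p}^2\le{\bf q}^2[1+O(b)]$, which is false once $b$ is fixed small enough. Together with (\ref{gap}), this shows that the new loop has no self-intersections when $h$ is small.

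Its segments $[\bk]$ and $[\bl]$ are now disjoint everywhere. Outside $\cal U$ this follows from (\ref{gap}) by shrinking the intervals. Inside the square, $[\bl]$ is a point on the sphere, so it could meet $[\bk]$ only at an endpoint $\bk(\hat u)$ with $\hat u\ne0$. That would be a second cusp of the original loop in the closed square, which is excluded for small $b$.

{\it (ii) Making the loop polygonal.} The new loop satisfies (\ref{gap}) with $\cal U$ empty and some $\kappa'>0$. Replace both curves by step functions and restore closure, keeping the total change below $\kappa'/3$ and below $h$. The result is polygonal and never intersects itself.

{\it (iii) The limit.} We have obtained polygonal loops $\cS_N$ whose densities converge to those of the given loop, uniformly on bounded time intervals. By Sec.~\ref{data} and Theorem~1, each $\cS_N$ is the limit of a sequence of global solutions. In the bounded-Lipschitz metric on the densities, this convergence is uniform for $0\le t\le N$, because the densities are uniformly Lipschitz in time. Choose for each $N$ a solution with $\delta<1/N$ which stays within $1/N$ of $\cS_N$ on $[0,N]$. This is the required sequence. $\square$

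\medskip
Given any such loop, any number of oscillations and any tolerance, there is thus a thin field theory loop which completes those oscillations and loses less than that fraction of its energy. The initial data in the proof carry small kinks chosen to avoid the overlap at the cusp. We have not shown that all data approaching a loop with cusps behave in this way.

\section{Analytic modelling}

\subsection{Radiation in the one-scale model}

Without friction, the VOS equation used in ref.~\cite{MSM} is
\begin{equation}
2\frac{dL}{dt_{\rm p}}=2HL(1+v^2)+\tilde c\,v+8\Sigma v^6e^{-L/L_{\rm d}},
\label{vos}
\end{equation}
where $t_{\rm p}$ is cosmic time, $H$ is the Hubble parameter and $v$ is the rms velocity. The last two terms represent loop production and massive radiation. The scenario of ref.~\cite{VAH} is modelled there by $\Sigma>0$ and $L_{\rm d}=\infty$.

For the motions in Theorems 1--3, the physical energy near the strings converges to $E=2\pi a\int\varepsilon\,ds$. This obeys $\dot E=\cH(1-2v^2)E$, which is (\ref{vos}) with both loss terms absent. A term with $L_{\rm d}=\infty$ would instead remove a fraction of order $8\Sigma v^6$ of the energy in a time $L$, however thin the string. Such a loss cannot come from smooth oscillations, or from kink collisions on polygonal strings. Nor is it a necessary consequence of cusps. This part of the extrapolation in ref.~\cite{MSM} therefore follows from the field equations.

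\subsection{Velocity estimation}

The velocities in ref.~\cite{MSM} required an empirical normalisation, and field-based estimators have since been introduced \cite{H17}. Positivity provides a pair which check each other. By (\ref{pos}), the vectors $(\rho,T^{0i}\pm J^{0i})$ are causal, so $T^{0i}T^{0i}+J^{0i}J^{0i}\le\rho^2$. For every field configuration, then,
\begin{equation}
v_-^2\equiv\frac{\int T^{0i}T^{0i}/\rho}{\int\rho}\;\le\;
v_+^2\equiv1-\frac{\int J^{0i}J^{0i}/\rho}{\int\rho}.
\end{equation}
Both converge to the Nambu value $v^2$ whenever the fields tend to non-intersecting strings. To see this, use $T^{0i}T^{0i}/\rho\ge2T^{0i}\xi^i-\rho\,\xi^i\xi^i$ with a continuous field $\xi$ approximating $\dot\bx$. This gives $\liminf v_-^2\ge v^2$. The same inequality for $J^{0i}$, with $\xi$ approximating $\bx'/\varepsilon$, gives $\limsup v_+^2\le v^2$.

\subsection{Remaining energy loss mechanisms}

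Our limits are taken with the worldsheet and the time interval fixed. A scaling network reconnects repeatedly and develops structure on ever smaller scales, and neither process is controlled here. The rapid decay of network loops seen in refs.~\cite{H21,BP23} is therefore not in conflict with our results. For polygonal initial strings, Theorem~1 does locate any such effect: a loss which survives as $\delta\to0$ must lie in the causal future of an intersection.

We have not obtained a rate of convergence at kinks or cusps, and so have not established the scalings found in refs.~\cite{Mat,PR} or the exponential cut-off in (\ref{vos}). Kinks on curved strings are covered only by the existence statement of Theorem~3, and kinks in an expanding universe are not covered. The positivity (\ref{pos}) has been used at critical coupling only.

\section{Conclusion}

We have shown that a single positivity property of $T^{\mu\nu}+J^{\mu\nu}$ controls the motion of thin, critically coupled Abelian-Higgs strings. It carries the Nambu description through kink collisions on polygonal strings, and it realises non-degenerate, non-self-intersecting loops with cusps as limits of field theory solutions for all time. It also bounds the radiation from smooth strings in an expanding universe and justifies the fat string algorithm for them.

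Whether massive radiation matters for a cosmological network still depends on reconnections and on the small-scale structure which they leave behind. The natural next step is a bound on the energy released by a single reconnection which vanishes with the string width.

\end{document}
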